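# The N-wave theorem in several space dimensions, and its failure for monotone schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the large-time profile in $L^1$ of every integrable entropy solution of $u_t+\operatorname{div}f(u)=0$, in every dimension $d\ge2$ and for every smooth flux whose nonlinear part does not vanish to infinite order at $0$. Generically the profile is an N-wave whose mass is itself a Burgers N-wave, in a second direction and in the time $\log t$. This solves the asymptotic problem left open by Serre–Silvestre and by Serre. We then show that monotone schemes on a generically oriented Cartesian grid miss this profile entirely, and we identify the profile that the Godunov and Engquist–Osher schemes produce instead.

## 1. Introduction and results

Consider Kruzhkov's entropy solution $u(t)=S_tu_0$ of
$$u_t+\operatorname{div}f(u)=0,\qquad X\in\mathbb R^d,\qquad u_0\in L^1(\mathbb R^d). \tag{1.1}$$
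For unbounded data, $S_t$ is extended by $L^1$ continuity.

### What was known

For $d=1$, solutions converge in $L^1$ to N-waves (Lax [La], Liu–Pierre [LP]). Ignat, Pozo and Zuazua [IPZ] asked which schemes retain this behaviour on a fixed mesh. For the Burgers equation they proved that the Godunov and Engquist–Osher schemes do, and that Lax–Friedrichs does not.

For $d\ge2$, the known results on integrable solutions give decay but no profile. Panov [Pa] proved uniform local decay, and Silvestre [Si] proved algebraic decay in $L^\infty$ for genuinely nonlinear fluxes. Serre and Silvestre [SS] obtained sharp dispersive estimates for the multidimensional Burgers equation
$$u_t+\partial_1\frac{u^2}2+\partial_2\frac{u^3}3+\dots+\partial_d\frac{u^{d+1}}{d+1}=0. \tag{1.2}$$
For bounded, compactly supported data they gave the bound $\|u(t)\|_\infty=O(t^{-1/2})$. They expected a fundamental solution to play a central role in the asymptotics. Serre [Se] then showed that the problem with a Dirac datum is ill-posed in the plane, and left the description of the asymptotics open. To my knowledge it has remained open, even for (1.2) with $d=2$.

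### The asymptotic profile

Let $d\ge2$ and let $f$ be smooth. Assume that $f^{(k)}(0)\neq0$ for some $k\ge2$, and take the least such $k$. This covers every real-analytic flux that is not affine. After the shift $X\mapsto X-tf'(0)$ and a linear change of coordinates, one of two cases holds.

- **Case I** (generic): $f^{(k)}(0)$ and $f^{(k+1)}(0)$ are linearly independent. Then $X=(x,y,z)\in\mathbb R\times\mathbb R\times\mathbb R^{d-2}$ and
$$f'(u)=(u^{k-1},u^k,0)+O(u^{k+1}).$$
- **Case II**: they are dependent. Then $X=(x,z)\in\mathbb R\times\mathbb R^{d-1}$ and
$$f'(u)=(u^{k-1}+cu^k,0)+O(u^{k+1}).$$

For $x>0$ and $t>1$, put
$$\rho=\Big(\frac xt\Big)^{1/(k-1)},\qquad v=\int_0^x\rho\,dx=\frac{k-1}k\,t\rho^k,\qquad s=\frac{k}{k^2-1}\log t. \tag{1.3}$$
The one-dimensional N-wave of mass $q$ is $N_q(t,x)=\rho\,\mathbf 1\{x>0,\ v<q\}$. For an integrable function $Q(z)\ge0$ (a number, if there is no variable $z$), define
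$$W_Q(t,X)=\begin{cases}N_{y/s}(t,x)\,\mathbf 1\{0<y<\sqrt{2Q(z)s}\}&\text{in Case I},\\[2pt] N_{Q(z)}(t,x)&\text{in Case II}.\end{cases}$$
Let $J$ be the reflection of $x$ if $k$ is even, and the reflection of $y$ (when present) if $k$ is odd. Write $u_\pm=\max(\pm u,0)$.

**Theorem 1.** *For every $u_0\in L^1(\mathbb R^d)$ there are unique integrable $Q_\pm\ge0$ such that*
$$\|u_+(t)-W_{Q_+}(t)\|_1+\|u_-(t)-W_{Q_-}(t)\circ J\|_1\longrightarrow0\qquad(t\to\infty).$$
*Moreover $\int Q_+-\int Q_-=\int u_0$, and $u_0\mapsto(Q_+,Q_-)$ is an $L^1$ contraction.*

For (1.2), the profile of $u$ is
$$W(t,X)=\frac xt\ \mathbf 1\Big\{\frac{x^2\log t}{3t}<y<\sqrt{\tfrac43\,Q_{\operatorname{sgn}x}(z)\log t}\Big\}.$$
In the plane, a nonnegative solution therefore remembers only its mass.

**Theorem 2.** *Let $u$ solve (1.2) with $d\ge2$ and bounded, compactly supported data. Put $\Lambda(t)=t^{1/2}(\log t)^{1/4}$. Then*
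$$\|u(t)\|_\infty\le \frac C{\Lambda(t)}\quad(t\ge2),\qquad \Lambda(t)^{1-1/p}\|u(t)-W(t)\|_p\to0\quad(1\le p<\infty).$$
*If $\int u_0\ne0$, then also $\|u(t)\|_\infty\ge c/\Lambda(t)$ for large $t$, with $c>0$.*

The main idea is that, in the coordinates (1.3), the space variable $x$ becomes the kinetic variable of a Burgers equation in $(s,y)$.

### Monotone schemes

Return to the original coordinates and fix a Cartesian mesh. By rescaling, all space and time steps equal $1$. Consider the schemes
$$u_j^{n+1}=u_j^n-\sum_{i=1}^d\big[g_i(u_j^n,u_{j+e_i}^n)-g_i(u_{j-e_i}^n,u_j^n)\big],\qquad j\in\mathbb Z^d. \tag{1.4}$$
Each $g_i$ is locally Lipschitz, nondecreasing in its first argument, nonincreasing in its second, and satisfies $g_i(u,u)=f_i(u)$. The $u_j^0$ are the cell averages of $u_0\in L^1\cap L^\infty$, and $u_\Delta$ is the piecewise constant numerical solution.

We assume a *strict CFL condition*: for some $\kappa>1$, the scheme with fluxes $\kappa g_i$ is order preserving on sequences bounded by $\|u_0\|_\infty$. This includes the Godunov, Engquist–Osher and modified Lax–Friedrichs schemes with a small enough time step.

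**Theorem 3.** *If $f^{(k)}(0)$ is not parallel to a grid axis, then every such scheme satisfies*
$$\int\min\big(|u_\Delta(t)|,|u(t)|\big)\,dX\longrightarrow0 .$$
*In particular, if $u_0\ge0$, then $\|u_\Delta(t)-u(t)\|_1\to2\|u_0\|_1$, however fine the mesh.*

So the positive result of [IPZ] does not survive on a generic grid. To see what replaces it, suppose that $f'(0)=0$, as in [IPZ], and that no component of $f''(0)$ vanishes. After reflecting axes and multiplying $u$ by a constant,
$$f_i(u)=f_i(0)+p_iu^2+O(u^3),\qquad p_i>0,\qquad \sum_ip_i=1.$$
Use the volume-preserving coordinates $\xi=\sum_iX_i$ and $\eta=(X_i-p_i\xi)_{i<d}$. Set
$$\mathcal H=\partial_\xi-\frac12\sum_{i,l<d}(p_i\delta_{il}-p_ip_l)\,\partial_{\eta_i}\partial_{\eta_l},\qquad \beta=\frac1{d+3},\qquad \alpha=\frac{d+1}{d+3}.$$

**Theorem 4.** *For each $M\ge0$, the problem*
$$B_t+\mathcal H(B^2)=0,\qquad B(0)=M\delta_0,$$
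*has a nonnegative weak solution $B_M=t^{-\alpha}F_M(\xi/t^{2\beta},\eta/t^\beta)$, with $F_M\in L^1\cap L^\infty$ depending only on $M$ and $(p_i)$, such that the following holds. For the Godunov and Engquist–Osher schemes and every $u_0\in L^1\cap L^\infty$, the limits $M_\pm=\lim_{t\to\infty}\|(u_\Delta)_\pm(t)\|_1$ exist, and*
$$\int\big|(u_\Delta)_\pm(t,X)-B_{M_\pm}(t,\pm X)\big|\,dX\longrightarrow0.$$

These schemes thus create a transverse porous-medium diffusion of width $t^{1/(d+3)}$. The true transverse width is at most of order $\sqrt{\log t}$. Grids aligned with $f^{(k)}(0)$ are not treated here.

## 2. Preliminaries

The semigroup $S_t$ preserves order and mass, contracts $L^1$, and does not increase total variation. We also use four published results.

- **(K)** [LPT] If $u\ge0$ is a bounded integrable entropy solution, then $\chi=\mathbf 1\{0<\lambda<u\}$ satisfies $\chi_t+f'(\lambda)\cdot\nabla\chi=\mu_\lambda$ for a measure $\mu\ge0$ supported in $\{\lambda\ge0\}$.
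- **(U)** [LP, Theorem 1.1] The equation $m_s+(m^2/2)_y=0$ has only one nonnegative entropy solution that is bounded in $L^1$, is bounded for $s$ away from $0$, and tends narrowly to $M\delta_0$ as $s\downarrow0$. It is $(y/s)\mathbf 1\{0<y<\sqrt{2Ms}\}$.
- **(D)** [Pa] If $f$ is not affine on any interval with endpoint $0$ and $u_0\in L^1\cap L^\infty$, then $\sup_K\int_K|u(t)|\to0$, where $K$ ranges over unit cubes.
- **(S)** [BP] The solutions with fluxes $f,\tilde f$ and the same datum $w\in L^\infty\cap BV$ differ in $L^1$ by at most $Ct\,TV(w)\sup_{|\lambda|\le\|w\|_\infty}|f'(\lambda)-\tilde f'(\lambda)|$.

The next lemma is classical.

**Lemma 5.** *Let $g$ be smooth, with $g(0)=0$ and $g'(w)=w^{k-1}+O(w^k)$. There are $\delta,C>0$ with the following property. If $w_t+g(w)_x=0$ and $w(0)$ has compact support, mass $q$ and values in $[0,\delta]$, then*
$$\|w(t)\|_\infty^k\le Cq/t,\qquad \|w(t)-N_q(t)\|_1\to0.$$
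*For $g=w^k/k$, the bound $w(0)\le\delta$ is not needed.*

*Proof.* Choose $\delta$ so small that $g$ is strictly convex on $[0,\delta]$, and let $U=\int_{-\infty}^xw$. By the Lax–Oleinik formula, for almost every $x$ with $w=w(t,x)>0$, the point $x_0=x-tg'(w)$ lies in the support of $w(0)$, and
$$t\big(wg'(w)-g(w)\big)=U(t,x)-U(0,x_0)\le q.$$
The left side equals $\frac{k-1}ktw^k(1+O(w))$, which gives the first bound. It also follows that the functions $t^{1/k}w(t,t^{1/k}x)$, $t\ge1$, are uniformly bounded, have uniformly bounded support, and have upper limit at most $N_q(1,x)$ almost everywhere. They have the same mass as $N_q$, so they converge to it in $L^1$. ∎

For fixed $z$, the profile $W_Q$ has mass $Q(z)$ and increases with $Q(z)$. Hence
$$\|W_Q(t)-W_{Q'}(t)\|_1=\|Q-Q'\|_1. \tag{2.1}$$
Also, $W_Q(t)$ is a mass-preserving dilation of a fixed function. In Case I the dilation factors are $t^{1/k}s^{-(k-1)/(2k)}$ in $x$ and $s^{1/2}$ in $y$. In Case II the factor is $t^{1/k}$ in $x$. Therefore
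$$\text{fixed translations of }t,\ x,\ y\text{ change }W_Q(t)\text{ by }o(1)\text{ in }L^1. \tag{2.2}$$

Say that a curve $u(t)$ of nonnegative functions *has a profile* if $\|u(t)-W_Q(t)\|_1\to0$ for some $Q$.

**Lemma 6.** *Suppose that for each $\varepsilon>0$ there are $T\ge0$ and a curve $u_\varepsilon$ with a profile such that $\sup_{t\ge0}\|u(T+t)-u_\varepsilon(t)\|_1\le\varepsilon$. Then $u$ has a profile.*

*Proof.* By (2.2), $\limsup_{t\to\infty}\|u(t)-W_{Q_\varepsilon}(t)\|_1\le\varepsilon$. By (2.1), $Q_\varepsilon$ is Cauchy in $L^1$ as $\varepsilon\to0$, and its limit gives the profile of $u$. ∎

## 3. The planar model

**Proposition 7.** *Let $u$ be the entropy solution of*
$$u_t+\Big(\frac{u^k}k\Big)_x+\Big(\frac{u^{k+1}}{k+1}\Big)_y=0 \tag{3.1}$$
*with a nonnegative datum in $C_c^\infty(\mathbb R^2)$ of mass $M$. Then $\|u(t)-W_M(t)\|_1\to0$, and $\|u(t)\|_\infty^k\le Ct^{-1}(\log t)^{-1/2}$ for $t\ge2$.*

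In this section constants may depend on the datum. The notation $\|\cdot\|$ means the total variation of a measure in $(v,y)$.

### Step 1. Change of variables

By (2.2) we may translate $t$, $x$ and $y$. Prescribe the datum at the time $t_0$ at which $s=2$. Translate it in $x$ so that it is supported in $\{x\ge x_0\}$ for some $x_0>0$ and lies below $\rho(t_0,\cdot)$. Comparison with one-dimensional rarefaction waves shows that both properties persist. So we can write
$$u=\rho\,\theta(s,v,y),\qquad 0\le\theta\le1,\qquad u\,dx\,dy=\theta\,dv\,dy.$$
The function $\theta$ belongs to $C([2,\infty);L^1)$ and is smooth for $s$ near $2$. On bounded time intervals it has compact support in $\{v>0\}$. Translate in $y$ so that $y>2v$ on the support of $\theta(2)$.

Put
$$h(\omega)=\frac{k+1}k(\omega-\omega^k).$$
This function is concave on $[0,\infty)$ and positive on $(0,1)$. In (K), substitute $\lambda=\rho\omega$, so that $dx\,d\lambda=dv\,d\omega$. The characteristic equations $\dot x=\lambda^{k-1}$, $\dot y=\lambda^k$, $\dot\lambda=0$ become
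$$\frac{dv}{ds}=-vh'(\omega),\qquad\frac{dy}{ds}=(k+1)v\omega^k,\qquad\frac{d\omega}{ds}=h(\omega).$$
Thus $\chi=\mathbf 1\{0<\omega<\theta\}$ satisfies
$$\chi_s+(k+1)v\omega^k\chi_y-(vh'(\omega)\chi)_v+(h(\omega)\chi)_\omega=\tilde\mu_\omega,\qquad\tilde\mu\ge0.$$
Integrating in $\omega$ gives
$$\theta_s+v(\theta^{k+1})_y=(vh(\theta))_v. \tag{3.2}$$
Define
$$R(\theta)=\int_0^\theta h'(\omega)^2\,d\omega,\qquad H(\theta)=(k+1)\int_0^\theta\omega^kh'(\omega)\,d\omega.$$
Integrating against the nondecreasing function $-h'(\omega)$, and using $\int_0^\theta hh''=h(\theta)h'(\theta)-R(\theta)$, gives
$$v\,R(\theta)_v\le h(\theta)_s+v\,H(\theta)_y-h(\theta)h'(\theta) \tag{3.3}$$
in the sense of distributions. The function $R$ is strictly increasing, and $c\theta\le R(\theta)\le C\theta$ on $[0,1]$.

### Step 2. The support

Testing (3.2) with $(v-v_0)_+$ shows that $\iint(v-v_0)_+\theta$ is nonincreasing. So $v$ is bounded on the support of $\theta$, uniformly in $s$.

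On $[0,1]$ we have $1-\theta^k\le1-\theta^{2k-2}\le2(1-\theta^{k-1})$. Hence $\theta-\theta^{k+1}\le2h(\theta)$, and for $s\ge2$
$$\frac d{ds}\iint(sv-y)_+\theta=\iint_{sv>y}v\big(\theta-\theta^{k+1}-sh(\theta)\big)\le0.$$
The integral vanishes at $s=2$. Therefore
$$\theta=0\quad\text{outside }\{0<v\le y/s\}. \tag{3.4}$$

### Step 3. A scale-invariant BV bound

We claim that
$$\|v\,R(\theta(s))_v\|+\|y\,R(\theta(s))_y\|\le C\qquad(s\ge2). \tag{3.5}$$

Entropy solutions of (3.1) are preserved by translations of $y$ and by the two scalings
$$u\mapsto a\,u(a^kt,ax,y),\qquad u\mapsto a^{-1}u(t,a^{k-1}x,a^ky).$$
On $\theta$, the first scaling acts as a translation of $s$. The second acts as the dilation $\theta\mapsto\theta(s,a^kv,a^ky)$. Apply $L^1$ contraction to $u$ and each transformed solution. Since $\theta$ is smooth and compactly supported near $s=2$, for small $\varepsilon>0$ and all $s\ge2$ each of
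$$\theta(s+\varepsilon,v,y),\qquad\theta(s,v,y+\varepsilon),\qquad\theta(s,e^\varepsilon v,e^\varepsilon y)$$
is within $C\varepsilon$ of $\theta(s,v,y)$ in $L^1(dv\,dy)$. The same holds for Lipschitz functions of $\theta$.

The first two estimates and the bound on $v$ show that the right side of (3.3) is a measure of total variation at most $C|I|$ on $I\times\mathbb R^2$, for every time interval $I$.

The difference between the right and left sides of (3.3) is a nonnegative measure. Test it with a function of $s$ alone, and use
$$\iint vR(\theta)_v=-\iint R(\theta)\ge-CM.$$
This shows that its mass on $I\times\mathbb R^2$ is also at most $C|I|$. So the same bound holds for $vR(\theta)_v$. Shrinking $I$ and using the $L^1$ continuity of $\theta$, we get $\|vR(\theta(s))_v\|\le C$ for every $s$.

The dilation estimate gives $\|vR(\theta)_v+yR(\theta)_y\|\le C$. This proves (3.5).

### Step 4. Decay

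By (3.5),
$$\int\operatorname*{ess\,sup}_{y>\sqrt s}\theta\,dv\le C\iint_{y>\sqrt s}|R(\theta)_y|\le Cs^{-1/2}.$$
For $y\le\sqrt s$, (3.4) shows that $\theta$ vanishes unless $v\le s^{-1/2}$. Hence the function $x\mapsto\operatorname{ess\,sup}_yu(t,x,y)$ has mass at most $Cs^{-1/2}$.

Use this function as a $y$-independent datum at time $t$. The resulting solution lies above $u$, so Lemma 5 gives
$$\|u(2t)\|_\infty^k\le Ct^{-1}s^{-1/2}.$$
This proves the decay claimed in Proposition 7. By (1.3), that decay says $v\theta^k\le Cs^{-1/2}$. Then (3.2) gives
$$\frac d{ds}\iint y\theta=\iint v\theta^{k+1}\le Cs^{-1/2}.$$
Together with (3.4), we obtain
$$v\theta^k\le Cs^{-1/2},\qquad\iint y\theta\le Cs^{1/2},\qquad\iint v\theta\le Cs^{-1/2}. \tag{3.6}$$

### Step 5. Compactness

For $s\ge2/T$, set $\theta^T(s,v,y)=\theta(Ts,v/\sqrt T,\sqrt T\,y)$. These functions have mass $M$ and satisfy (3.4)–(3.6) with the same constants. Equations (3.2) and (3.3) become
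$$\theta^T_s+v\big((\theta^T)^{k+1}\big)_y=\nu^T_v,\qquad\nu^T:=Tv\,h(\theta^T)\ge0, \tag{3.7}$$
$$vR(\theta^T)_v\le T^{-1}\big(h(\theta^T)_s+vH(\theta^T)_y\big)-h(\theta^T)h'(\theta^T). \tag{3.8}$$
Testing (3.7) with $v$ gives
$$\int_\sigma^\infty\!\!\iint\nu^T\le\iint v\,\theta^T(\sigma)\le C\sigma^{-1/2}. \tag{3.9}$$

Fix $s>0$. By (3.5), $R(\theta^T(s))$ is bounded in $BV_{\rm loc}$ of the open quadrant $\{v>0,\ y>0\}$. The functions $\theta^T(s)$ vanish outside this quadrant, are bounded by $1$, and are tight by (3.6). Since $R$ has a continuous inverse, they are relatively compact in $L^1$.

By (3.7) and (3.9), for each test function $\varphi(v,y)$ the function $s\mapsto\iint\varphi\,\theta^T(s)$ has locally bounded variation, uniformly in $T$. Apply Helly's theorem to a countable dense set of test functions. Every sequence $T\to\infty$ then has a subsequence along which
$$\theta^T(s)\to\theta^\infty(s)\quad\text{in }L^1,\ \text{for every }s>0.$$

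### Step 6. The limit

By (3.9), $h(\theta^\infty)=0$ almost everywhere, so $\theta^\infty$ takes only the values $0$ and $1$. Passing to the limit in (3.8) gives $R(\theta^\infty)_v\le0$ on $\{v>0\}$. Therefore, almost everywhere,
$$\theta^\infty=\mathbf 1\{0<v<m(s,y)\},\qquad m:=\int\theta^\infty\,dv.$$

Let $E$ be smooth and convex. Multiply (3.7) by $E'(v)$ and integrate in $v$. The right side becomes $-\int E''\nu^T\,dv\le0$. By (3.4), $v$ is bounded on the support locally in $(s,y)$, so we may pass to the limit:
$$E(m)_s+\Big(\int_0^mvE'(v)\,dv\Big)_y\le0.$$
Thus $m$ is an entropy solution of the Burgers equation. It is nonnegative and has mass $M$. By (3.6), $m\le Cs^{-1/2}$ and $\int|y|\,m\le Cs^{1/2}$, so $m(s)\to M\delta_0$ narrowly. By (U),
$$m=\frac ys\,\mathbf 1\{0<y<\sqrt{2Ms}\}$$
for almost every $s$.

By (3.6) and (3.7), $\big|\frac d{ds}\iint\varphi(y)\theta^T\big|\le C\|\varphi'\|_\infty s^{-1/2}$. So $m(s)$ is weakly continuous, and the formula for $m$ holds at $s=1$. Since also $0\le\theta^\infty(1)\le\mathbf 1\{0<v\le y\}$, we conclude that
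$$\theta^\infty(1)=\mathbf 1\{0<v<y<\sqrt{2M}\}.$$
This limit does not depend on the subsequence. Taking $T=s(t)$ and undoing the changes of variables gives $\|u(t)-W_M(t)\|_1\to0$. ∎

## 4. Proofs of Theorems 1 and 2

**Reduction to one sign.** Comparison gives $S_t(u_+(T))\ge u_+(T+t)$. Hence
$$\|S_t(u_+(T))-u_+(T+t)\|_1=\|u_+(T)\|_1-\|u_+(T+t)\|_1. \tag{4.1}$$
So $\|u_+(t)\|_1$ is nonincreasing, and (4.1) tends to $0$ as $T\to\infty$, uniformly in $t$. The function $-u\circ J$ solves an equation in the same case as $u$, so the same argument applies to $u_-$. By Lemma 6 and $L^1$ contraction, it suffices to show that $u$ has a profile when $0\le u_0\in C_c^\infty$.

**Reduction to small amplitude.** Take $\delta$ from Lemma 5 for $g=f_1-f_1(0)$. By (D), $\varepsilon(t):=\sup_K\int_Ku(t)\to0$. For $\lambda>\delta$, the set $\{u(t)>\lambda\}$ has measure at most $\varepsilon(t)/\delta$ in each unit cube. For large $t$, sum the relative isoperimetric inequality over a tiling by unit cubes:
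$$|\{u(t)>\lambda\}|\le C(\varepsilon(t)/\delta)^{1/d}\operatorname{Per}\{u(t)>\lambda\}.$$
The coarea formula now gives
$$\|(u(t)-\delta)_+\|_1\le C(\varepsilon(t)/\delta)^{1/d}\,TV(u_0)\to0.$$
By Lemma 6, we may restart from $\min(u(T),\delta)$. So assume that $u_0\in BV$ has compact support and values in $[0,\delta]$. Comparison with a solution depending only on $(t,x)$ gives $\|u(t)\|_\infty\le Ct^{-1/k}$, by Lemma 5.

**Reduction to the model flux.** Let $\Sigma_t$ be the semigroup with flux $(u^k/k,\ u^{k+1}/(k+1),\ 0)$ in Case I, and with flux $(f_1,0)$ in Case II. The derivative of this flux differs from $f'$ by $O(u^{k+1})$. Apply (S) on short time intervals along the trajectory $u$, and add the errors using the contractivity of $\Sigma$:
$$\|u(T+t)-\Sigma_tu(T)\|_1\le C\,TV(u_0)\int_T^\infty\tau^{-1-1/k}\,d\tau\le CT^{-1/k}.$$
By Lemma 6 and density, it remains to show that $\Sigma_tw$ has a profile when $0\le w\in C_c^\infty$.

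The semigroup $\Sigma$ acts separately on each slice $z=\text{const}$. Let $Q(z)$ be the mass of $w$ on that slice. Proposition 7 in Case I, or Lemma 5 in Case II, gives convergence on each slice. (In Case II we approximate by data bounded by $\delta$.) The error on a slice is at most $2Q(z)$, so dominated convergence gives $\|\Sigma_tw-W_Q(t)\|_1\to0$.

The uniqueness of $Q_\pm$, the mass identity and the contraction property follow from (2.1) and the corresponding properties of $S_t$. Theorem 1 is proved. ∎

**Proof of Theorem 2.** Solutions of (3.1) with $k=2$ are $z$-independent solutions of (1.2), and (3.1) is invariant under $u\mapsto-u\circ J$. Comparison from both sides and Proposition 7 give $\|u(t)\|_\infty\le C/\Lambda(t)$. The functions
$$\Lambda(t)\,u\big(t,\ t^{1/2}(\log t)^{-1/4}x,\ (\log t)^{1/2}y,\ z\big)$$
are therefore uniformly bounded. By Theorem 1 they converge in $L^1$ to $W(e,\cdot)$. So they converge in every $L^p$ with $p<\infty$, which is the second claim. If $\int u_0\ne0$, the limit is nonzero, which gives the lower bound. ∎

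## 5. Proof of Theorem 3

The scheme is a convex combination of the identity and the scheme with fluxes $\kappa g_i$, so it preserves order. It also preserves mass and constants, and hence contracts $\ell^1$ [CM].

Relabel the axes so that $f_1^{(k)}(0)\ne0$. By hypothesis, $f^{(k)}(0)$ is not parallel to $e_1$. Let $\Omega_n$ be the set of cells within distance $\log n$ of the segment
$$\{nf'(0)+xf^{(k)}(0):\ |x|\le n^{1/k}\log n\}.$$
By Theorem 1, the integral of $|u(t)|$ outside $\Omega_n$ tends to $0$ for $n\le t<n+1$. The set $\Omega_n$ has at most $Cn^{1/k}(\log n)^d$ cells, and at most $C\log n$ of them lie on any grid line in direction $e_1$.

It suffices to prove that $\sum_{j\in\Omega_n}|u_j^n|\to0$. By comparison and a change of sign, we may assume $u^n\ge0$. Write $M=\|u^0\|_1$, $E_n=\|u^n\|_2^2$ and $(\nabla_1u)_j=u_{j+e_1}-u_j$.

**Dissipation.** We use a form of the weak BV inequality of [EGH]. Let $r=u^{n+1}-u^n$. The sum $\sum_j\int_{u_j^n}^{u^n_{j+e_i}}f_i$ telescopes to $0$, so summation by parts gives $\langle u^n,r\rangle=-D$, where
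$$D=\sum_{i,j}\int_{u_j^n}^{u^n_{j+e_i}}\big(f_i(\lambda)-g_i(u^n_j,u^n_{j+e_i})\big)\,d\lambda.$$
By the monotonicity of $g_i$, each term equals the integral of the absolute value of its integrand over the interval between the two states.

The scheme with fluxes $\kappa g_i$ does not increase $\sum_j(u_j-c)_+$ for any $c\ge0$, so it does not increase the $\ell^2$ norm. Thus $\|u^n+\kappa r\|_2\le\|u^n\|_2$, that is, $\kappa\|r\|_2^2\le2D$. It follows that
$$E_n-E_{n+1}=2D-\|r\|_2^2\ge2(1-1/\kappa)D.$$

For some $\delta>0$ we have $|f_1(a)-f_1(b)|\ge c|a-b|^k$ on $[0,\delta]$. Pairing points at distance $(b-a)/2$ gives $\int_a^b|f_1-g|\ge c(b-a)^{k+1}$ for every constant $g$ and $0\le a<b\le\delta$. Therefore
$$E_n-E_{n+1}\ge c\,\|\nabla_1\min(u^n,\delta)\|_{k+1}^{k+1}. \tag{5.1}$$

Every $w\in\ell^1$ satisfies $\|w\|_\infty^2\le2\|w\|_1\|\nabla_1w\|_\infty$. The left side of (5.1) tends to $0$, so
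$$\|u^n\|_\infty\to0. \tag{5.2}$$
For large $n$ the truncation in (5.1) can be dropped. Since $E_n\le M\|u^n\|_\infty$, we get $E_n-E_{n+1}\ge cE_n^{2k+2}$. Hence
$$E_n\le Cn^{-\gamma},\qquad\gamma=\frac1{2k+1}.$$

**Spreading.** By (5.1), for each large $n$ there is $n_0\in[n/2,n]$ with $\|\nabla_1u^{n_0}\|_{k+1}^{k+1}\le Cn^{-1-\gamma}$. Put $\lambda=n^{-(1+\gamma/2)/k}$. At most $M/\lambda$ cells have $u^{n_0}_j>\lambda$, so Hölder's inequality gives
$$\|\nabla_1\max(u^{n_0},\lambda)\|_1\le(2M/\lambda)^{k/(k+1)}\|\nabla_1u^{n_0}\|_{k+1}\le Cn^{-\gamma/(2k+2)}.$$

Run the scheme from $\max(u^{n_0},\lambda)$ at time $n_0$ up to time $n$, and write the result as $\lambda+w$. Then $0\le w\in\ell^1$ and $u^n\le\lambda+w$. By contraction, $\|\nabla_1w\|_1\le Cn^{-\gamma/(2k+2)}$. On each grid line in direction $e_1$, the maximum of $w$ is at most its variation along that line. Therefore
$$\sum_{j\in\Omega_n}u_j^n\le C\lambda\, n^{1/k}(\log n)^d+C(\log n)\,n^{-\gamma/(2k+2)}\longrightarrow0.\qquad∎$$

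## 6. Proof of Theorem 4

We first study the model scheme
$$w^{n+1}=w^n-L\big((w^n)^2\big),\qquad L=I-P,\qquad(Pw)_j=\sum_ip_iw_{j-e_i}, \tag{6.1}$$
with $0\le w^0\le1/8$ of mass $M$. It preserves order and mass in this range. Steps 1 and 2 adapt the homogeneity estimate of Bénilan–Crandall [BC] and the Green function method of Bonforte–Vázquez [BV]. Step 4 adapts Pierre's uniqueness argument [Pi].

### Step 1. Monotonicity in time

We claim that
$$w^{n+1}\ge\Big(1-\frac1{n+8}\Big)w^n. \tag{6.2}$$
For $n=0$ this follows from $w^1\ge w^0-(w^0)^2$.

Assume it for $n$. Put $\delta=1/(n+8)$ and $\zeta=w^{n+1}-(1-\delta)w^n\ge0$. Then $(w^{n+1})^2=(1-\delta)^2(w^n)^2+b$ with $0\le b\le\zeta/4$. Hence
$$\begin{aligned}w^{n+2}-w^{n+1}&=(1-\delta)^2(\zeta-\delta w^n)-Lb\\&\ge-\delta(1-\delta)^2w^n\ \ge\ -\delta(1-\delta)w^{n+1}.\end{aligned}$$
Since $\delta(1-\delta)\le1/(n+9)$, this proves (6.2). In particular $(n+7)w^n$ is nondecreasing. By mass conservation,
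$$\|w^{n+1}-w^n\|_1\le\frac{2M}{n+8}. \tag{6.3}$$

### Step 2. Decay

Let $\mathsf G$ be the convolution kernel of $\sum_{l\ge0}P^l$. It vanishes for $\xi<0$. On $\{\xi=l\}$ it is the multinomial distribution with $l$ trials and probabilities $p_i$.

Let $G$ be the Gaussian fundamental solution of the heat operator $\mathcal H$, with $G=0$ for $\xi\le0$. The local limit theorem for the multinomial distribution says that $\mathsf G=G+o(\xi^{-(d-1)/2})$ at lattice points as $\xi\to\infty$, uniformly in $\eta$. In particular $\mathsf G\le C\xi^{-(d-1)/2}$ for $\xi\ge1$.

The potential $\Psi^n=\mathsf G*w^n$ satisfies
$$L\Psi^n=w^n,\qquad\Psi^{n+1}=\Psi^n-(w^n)^2=\Psi^n-(L\Psi^n)^2. \tag{6.4}$$
By (6.2), $(w^n)^2\le\Psi^n/(n+8)$. Splitting $\mathsf G$ at $\xi=N$ gives
$$(n+8)\|w^n\|_\infty^2\le N\|w^n\|_\infty+CMN^{-(d-1)/2}.$$
Take $N=\lceil(n+1)^{2\beta}\rceil$. Then
$$\|w^n\|_\infty\le C(n+1)^{-\alpha}, \tag{6.5}$$
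where $C$ depends only on $M$ and $(p_i)$.

### Step 3. Weak limits

In Steps 3–5, assume that $w^0$ has finite support. The increments of $\eta$ under $P$ have mean zero. So $\sum_j(|\xi|+|\eta|^2)w_j^n$ grows in one step by at most $C\|w^n\|_2^2\le C(n+1)^{-\alpha}$. It is therefore $O((n+1)^{2\beta})$.

Extend $w^n$, $\Psi^n$ and $\mathsf G$ as piecewise constant functions on cells centred at lattice points, and put
$$w_T=T^\alpha w(Tt,T^{2\beta}\xi,T^\beta\eta),\qquad\Psi_T=T^{(d-1)\beta}\Psi(Tt,T^{2\beta}\xi,T^\beta\eta).$$
Define $G_T$ from $\mathsf G$ by the same scaling as $\Psi_T$. Then $\Psi_T=G_T*w_T$ at the rescaled lattice points.

The functions $w_T(t)$ have mass $M$, are bounded by $Ct^{-\alpha}$, and satisfy
$$\int(|\xi|+|\eta|^2)\,w_T(t)\le Ct^{2\beta}+o(1),\qquad\|w_T(t')-w_T(t)\|_1\le2M\Big|\log\frac{t'}t\Big|+o(1). \tag{6.6}$$
Along a subsequence, $w_T(t)\rightharpoonup B(t)$ weakly in $L^1$, locally uniformly in $t>0$. The limit lies in $C((0,\infty);L^1)$, satisfies $B\le Ct^{-\alpha}$, and tends narrowly to $M\delta_0$ as $t\downarrow0$.

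By the local limit theorem and Scheffé's lemma, $G_T\to G$ in $L^1(\{\xi<N\})$ for every $N$. On $\{\xi\ge N\}$ both kernels are $O(N^{-(d-1)/2})$. So $G_T\to G$ in $L^1+L^\infty$, and $G$ is a limit of $C_c$ functions in that norm. Consequently
$$\Psi_T\to\Phi:=G*B\quad\text{locally uniformly},\qquad\Phi\in C\big((0,\infty);C_0(\mathbb R^d)\big).$$

### Step 4. The limit is unique

In the last expression of (6.4), replace the square by the function equal to $a_+^2$ for $a\le1/2$ and to $a-1/4$ for $a\ge1/2$. This does not affect our solution. The resulting scheme for $\Psi$ is order preserving and commutes with constants. By Taylor's formula, its rescaling is consistent with
$$\Phi_t+(\mathcal H\Phi)_+^2=0. \tag{6.7}$$
Locally uniform limits of monotone consistent schemes are viscosity solutions [BS], so $\Phi$ is a viscosity solution of (6.7).

The nonlinearity in (6.7) is continuous, degenerate elliptic, and depends only on derivatives of $\Phi$. So the comparison principle holds on balls [CIL, Theorem 8.2]. By taking large balls, it holds for solutions in $C([t_1,t_2];C_0)$.

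Next we show that
$$\Phi(t)\uparrow MG\quad\text{at every point, as }t\downarrow0. \tag{6.8}$$
By (6.4), $\Phi$ is nonincreasing in $t$. It tends to $MG$ in distributions as $t\downarrow0$, so $\Phi(t)\le MG$ almost everywhere. By continuity this holds at every point other than the origin. It holds at the origin too, by approaching from $\xi<0$. Conversely, $G$ is lower semicontinuous and $B(t)\to M\delta_0$ narrowly, so $\liminf_{t\downarrow0}\Phi(t)\ge MG$ everywhere. This proves (6.8).

Let $\Phi,\tilde\Phi$ be two such limits with the same $M$, possibly from different data. Fix $\sigma>0$. By (6.8), the functions $(\Phi(\sigma)-\tilde\Phi(\tau))_+\in C_0$ decrease pointwise to $0$ as $\tau\downarrow0$. By Dini's theorem they do so uniformly. The comparison principle gives $\Phi(\sigma+t)\le\tilde\Phi(\tau+t)+o(1)$. Letting $\tau\to0$ and then $\sigma\to0$ gives $\Phi\le\tilde\Phi$. By symmetry, $\Phi=\tilde\Phi$.

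Hence $B=\mathcal H\Phi$ depends only on $M$ and $(p_i)$; call it $B_M$. The whole family $w_T$ converges weakly to it. So $B_M$ is invariant under the scaling and has the form stated in Theorem 4.

### Step 5. Strong convergence

Fix $(\xi,\eta)$ and a sequence $T\to\infty$. By (6.4), $w_T^2\to-\Phi_t$ as distributions in $t$. By Step 1, the functions
$$t\longmapsto T^{-2}(\lfloor Tt\rfloor+7)^2\,w_T^2$$
are nondecreasing. They are locally bounded and converge in distributions, so they converge for almost every $t$.

Thus $w_T$ converges almost everywhere in $(t,\xi,\eta)$, necessarily to $B_M$. With (6.5) and (6.6), this gives $w_T(1)\to B_M(1)$ in $L^1$, that is,
$$\|w(t)-B_M(t)\|_1\to0. \tag{6.9}$$
Also $\Phi_t=-B_M^2$, and applying $\mathcal H$ gives the equation for $B_M$.

### Step 6. General data and fluxes

Choosing ordered data in (6.9) shows that $\|B_M(t)-B_{M'}(t)\|_1=|M-M'|$. By self-similarity, fixed time shifts change $B_M(t)$ by $o(1)$ in $L^1$. So Lemma 6 holds for the family $B_M$, and (6.9) extends to all summable data with values in $[0,1/8]$.

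Now let $u^n$ solve the Godunov or Engquist–Osher scheme. The identity (4.1) holds for the scheme, so $M_\pm$ exist. The sequence $-u^n_{-j}$ solves the same type of scheme with flux $f(-u)$, which has the same $p_i$. As in Section 4, we may therefore assume $u^n\ge0$, with mass $M$.

By (5.2), $\|u^N\|_\infty\to0$. For small nonnegative states each $f_i$ is increasing, so both numerical fluxes reduce to $g_i(a,b)=f_i(a)$. On such states $w$, one step of (1.4) and one step of (6.1) differ in $\ell^1$ by at most $C\|w\|_\infty^2\|w\|_1$.

Let $w^n$ solve (6.1) with $w^0=u^N$, where $N$ is large. By contraction and (6.5),
$$\sup_n\|u^{N+n}-w^n\|_1\le CM\sum_{l\ge0}\min\big(\|u^N\|_\infty,\ C(l+1)^{-\alpha}\big)^2.$$
Since $d\ge2$, we have $2\alpha>1$, so the right side tends to $0$ as $N\to\infty$. Lemma 6 completes the proof. ∎

## References

[BC] Ph. Bénilan, M. G. Crandall, Regularizing effects of homogeneous evolution equations, in *Contributions to Analysis and Geometry*, Johns Hopkins Univ. Press, 1981.

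[BP] F. Bouchut, B. Perthame, Kružkov's estimates for scalar conservation laws revisited, *Trans. Amer. Math. Soc.* 350 (1998).

[BS] G. Barles, P. E. Souganidis, Convergence of approximation schemes for fully nonlinear second order equations, *Asymptotic Anal.* 4 (1991).

[BV] M. Bonforte, J. L. Vázquez, A priori estimates for fractional nonlinear degenerate diffusion equations on bounded domains, *Arch. Ration. Mech. Anal.* 218 (2015).

[CIL] M. G. Crandall, H. Ishii, P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, *Bull. Amer. Math. Soc.* 27 (1992).

[CM] M. G. Crandall, A. Majda, Monotone difference approximations for scalar conservation laws, *Math. Comp.* 34 (1980).

[EGH] R. Eymard, T. Gallouët, R. Herbin, Finite volume methods, in *Handbook of Numerical Analysis* VII, 2000.

[IPZ] L. I. Ignat, A. Pozo, E. Zuazua, Large-time asymptotics, vanishing viscosity and numerics for 1-D scalar conservation laws, arXiv:1306.4831.

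[La] P. D. Lax, Hyperbolic systems of conservation laws II, *Comm. Pure Appl. Math.* 10 (1957).

[LP] T.-P. Liu, M. Pierre, Source-solutions and asymptotic behavior in conservation laws, *J. Differential Equations* 51 (1984).

[LPT] P.-L. Lions, B. Perthame, E. Tadmor, A kinetic formulation of multidimensional scalar conservation laws and related equations, *J. Amer. Math. Soc.* 7 (1994).

[Pa] E. Yu. Panov, On decay of entropy solutions to multidimensional conservation laws, arXiv:1904.01370.

[Pi] M. Pierre, Uniqueness of the solutions of $u_t-\Delta\varphi(u)=0$ with initial datum a measure, *Nonlinear Anal.* 6 (1982).

[Se] D. Serre, Source-solutions for the multi-dimensional Burgers equation, arXiv:2002.07428.

[Si] L. Silvestre, Oscillation properties of scalar conservation laws, arXiv:1708.03401.

[SS] D. Serre, L. Silvestre, Multi-dimensional Burgers equation with unbounded initial data: well-posedness and dispersive estimates, arXiv:1808.07467.
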